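\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{de}{Definition}[section]
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}[theointro]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ww}{\mathbf w}
\newcommand{\cH}{\mathcal H}
\newcommand{\temp}{\mathrm{temp}}

\title{Solidity in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finite von Neumann algebra is solid, in the sense of Ozawa, when each of its diffuse subalgebras has an amenable relative commutant. We prove that the von Neumann algebra of a lattice in $\SL_3(\Q_p)$ is solid if and only if the lattice contains no copy of $\Z\times F_2$.

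This applies to the arithmetic lattices defined by division algebras. To our knowledge, these are the first lattices in a simple group of higher rank, and the first groups that are not bi-exact, whose factors are known to be solid. It follows that solidity of group factors is not preserved by measure equivalence.

The proof studies how divergent sequences contract the harmonic measure on the boundary of the building. Its main ingredient is a rigidity statement for the sequences that diverge along a wall.
\end{abstract}

\section*{Introduction}

Ozawa \cite{Oz} called a finite von Neumann algebra \emph{solid} if the relative commutant of every diffuse von Neumann subalgebra is amenable. He proved that the von Neumann algebra $L\Gamma$ of a hyperbolic group is solid. His argument applies to all \emph{bi-exact} groups \cite[Chapter~15]{BO}, that is, to groups acting amenably on a boundary which is small at infinity.

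There is one evident obstruction: $L\Gamma$ is not solid if $\Gamma$ contains $\Z\times F_2$. Some lattices of higher rank avoid it, but the usual ways of proving solidity do not apply to them. Property (T) rules out the approach through derivations \cite{Pet}. Bi-exactness fails because, by a theorem of Sako \cite{Sak}, it is invariant under measure equivalence, and the ambient group has other lattices which do contain $\Z\times F_2$. This leaves two questions. Can a lattice in a simple group of higher rank have a solid von Neumann algebra? Must a group with a solid von Neumann algebra be bi-exact? We answer both.

\paragraph*{Solidity among $p$-adic lattices.} Our main result says that, in $\SL_3(\Q_p)$, the evident obstruction is the only one.

\begin{theointro}\label{theo:main}
Let $p$ be a prime number, and let $\Gamma$ be a lattice in $\SL_3(\Q_p)$. Then $L\Gamma$ is solid if and only if $\Gamma$ has no subgroup isomorphic to $\Z\times F_2$.
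\end{theointro}

Both cases occur for every $p$. Lattices defined by hermitian forms contain $\Z\times F_2$. Lattices defined by division algebras, like the one behind Mumford's fake projective plane \cite{Mum}, do not.

\begin{corintro}\label{cor:main}
For every prime $p$, there is a torsion-free lattice $\Gamma$ in $\SL_3(\Q_p)$ such that $L\Gamma$ is a solid $\mathrm{II}_1$ factor. The group $\Gamma$ is not bi-exact, and it is measure equivalent to a group whose von Neumann algebra is a non-solid factor.
\end{corintro}

\paragraph*{Earlier work.} Boutonnet, Ioana and Peterson \cite{BIP} brought boundary methods to higher rank. They introduced proper proximality, as well as a directional form of bi-exactness which deals with the sequences that diverge in regular directions. Horbez, Huang and L\'ecureux \cite{HHL} proved proper proximality for groups acting on affine buildings, by showing that divergent sequences contract almost every simplex of a suitable type at infinity, with respect to the harmonic measure. Their idea of asking for north-south dynamics only almost everywhere is our starting point.

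Bassi and R\u adulescu \cite{BR} studied the left-right representation of $\SL_3(\Z)$ at infinity, and proved that certain parts of it are tempered. Drimbe, Hoff and Ioana \cite{DHI} obtained primeness, which is weaker than solidity, for irreducible lattices in products of rank one groups. Ding and Peterson \cite{DP} found solid von Neumann algebras that are not bi-exact, but their examples are not built from groups. Recent progress on proper proximality \cite{OTY} and on relative bi-exactness \cite{CTY} concerns groups with hyperbolic features.

\paragraph*{A word on the proofs.} A weakly null sequence of unitaries of $L\Gamma$ gives a vector in a representation of $\Gamma\times\Gamma$ carried by the divergent sequences of $\Gamma$. We split this representation into a tempered part and a mixing part. If the unitaries commute with a diffuse algebra, then the vector has no mixing component, and the last step of Ozawa's proof applies.

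Regular sequences contract almost every chamber to a single one, so they belong to the tempered part. The difficulty lies with the sequences that diverge along a wall. They only contract the harmonic measure $\nu$ of the projective plane, to a point whose stabilizer in $\SL_3(\Q_p)$ is not amenable. We average the measures $g\nu$, and compare the amounts of information that the result carries in the various tangent directions. This gives a function on the tree of the tangent plane which is convex up to finite errors.

If this function singles out a center or at most two ends, we are again in the tempered part. Otherwise it is flat on a tripod. An additive lemma in $\Z/p^2\Z$ then forces the measure to be nearly uniform or nearly a point mass, at all but finitely many scales. If it is uniform at the finest scales, we get temperedness by comparison with $L^2(\SL_3(\Q_p))$. Atoms are handled by the assumption on $\Gamma$. In the remaining case, north-south dynamics give mixing.

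Several tools are borrowed. The analysis scale by scale is in the spirit of the entropy methods of \cite{EKL,HS}. The use of Hellinger affinities goes back to Kakutani \cite{Kak}, and the additive lemma is a relative of the Kac--Bernstein theorem. Lemma~\ref{lemma:positive} combines Herz majorization with a standard use of rapid decay.

\paragraph*{Perspectives.} We do not treat lattices in $\SL_3(\mathbb R)$, and in particular we do not decide whether $L(\SL_3(\Z))$ is solid. The additive lemma fails for other non-archimedean local fields. We also leave open whether the mixing part is tempered, which would give the Akemann--Ostrand property.

\paragraph*{Organization of the paper.} Section~\ref{sec:criteria} contains general criteria for solidity and temperedness. The rigidity statement is proved in Section~\ref{sec:boundary}, and Theorem~\ref{theo:main} in Section~\ref{sec:lattices}. Section~\ref{sec:applications} gives the examples and proves Corollary~\ref{cor:main}.

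\setcounter{tocdepth}{2}
\tableofcontents

\section{Solidity and the representation at infinity}\label{sec:criteria}

In this section, $\Gamma$ is a countable group with an integer-valued length function $|\cdot|$ whose balls grow at most exponentially. We denote by $\lambda$ the regular representation of $\Gamma\times\Gamma$. A unitary representation is \emph{tempered} if it is weakly contained in $\lambda$.

\subsection{The representation at infinity}

Fix a nonprincipal ultrafilter $\omega$ on $\N$. A sequence $(w_\alpha)_{\alpha\in\N}$ of probability measures on $\Gamma$ is \emph{admissible} if it tends to $0$ pointwise, and there is $b\ge0$ such that
\[
w_\alpha(\gamma g\delta^{-1})\le e^{b(|\gamma|+|\delta|)}w_\alpha(g)\qquad\text{for all }\alpha,\gamma,g,\delta.
\]
Let $(\Omega,\ww)$ be the ultraproduct of the probability spaces $(\Gamma,w_\alpha)$, with its Loeb measure. A sequence of functions $\varphi_\alpha:\Gamma\to\mathbb R$ defines a measurable function $g=(g_\alpha)\mapsto\lim_\omega\varphi_\alpha(g_\alpha)$ from $\Omega$ to $[-\infty,+\infty]$. By Markov's inequality, it is finite almost everywhere if the $\varphi_\alpha$ are bounded in $\ell^1(w_\alpha)$.

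We will usually drop the index $\alpha$. An expression involving $g\in\Omega$ is then computed for each $\alpha$, and the limit along $\omega$ is taken afterwards. In a supremum of the form $\sup_j$, the limit is taken first, for each fixed integer $j$.

The formula $(\gamma,\delta)g=\gamma g\delta^{-1}$ defines a nonsingular action of $\Gamma\times\Gamma$ on $\Omega$. Let $\pi$ be the Koopman representation on $\cH=L^2(\Omega,\ww)$. The map $(f_\alpha)\mapsto(f_\alpha\sqrt{w_\alpha})$, defined on uniformly bounded sequences, embeds $\pi$ in the ultrapower of the left-right representation on $\ell^2\Gamma$. Let $\cH_\temp$ be the largest tempered subrepresentation of $\cH$. It consists of the vectors $\eta$ such that $\|\pi(f)\eta\|\le\|\lambda(f)\|\,\|\eta\|$ for all $f\in\mathbb C[\Gamma\times\Gamma]$.

\begin{de}
Let $E\subseteq\Omega$ be measurable. We say that $E$ is \emph{tempered} if $L^2(E)\subseteq\cH_\temp$.

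Put $c_E(\gamma,\delta)=\langle\pi(\gamma,\delta)1_E,1_E\rangle$, and let $c_E^{r,s}$ be the finite block of this matrix where $|\gamma|=r$ and $|\delta|=s$. We say that $E$ is \emph{mixing} if the operator norms satisfy $\sum_{r,s}\|c_E^{r,s}\|<\infty$.
\end{de}

A countable union of tempered sets is tempered.

\subsection{A criterion for solidity}

\begin{lemma}\label{lemma:criterion}
Assume that $\Gamma$ is exact. Assume that for every admissible sequence, $\Omega$ is covered, up to a null set, by a tempered set and an increasing sequence of mixing sets. Then $L\Gamma$ is solid.
\end{lemma}

\begin{proof}
Let $M=L\Gamma$, with trace $\tau$. It suffices to show that $Q=A'\cap M$ is amenable for every diffuse abelian subalgebra $A$. Choose unitaries $x_\alpha\in A$ tending weakly to $0$, and view them in $\ell^2\Gamma$. For $b$ large, let $w_\alpha$ be the probability measure proportional to
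\[
g\mapsto\sum_{\gamma,\delta}e^{-b(|\gamma|+|\delta|)}|x_\alpha(\gamma g\delta^{-1})|^2 .
\]
This sequence is admissible, and the functions $x_\alpha/\sqrt{w_\alpha}$ are uniformly bounded. So $x=(x_\alpha)$ belongs to $\cH$. Let $y$ be its component orthogonal to $\cH_\temp$. It is supported on the union of the mixing sets.

By Kaplansky's theorem, there are contractions $q_k\in\mathbb C\Gamma$ with $\|q_k-x_k\|_2\to0$. The contraction $\eta\mapsto q_k\eta q_k^*$ of $\cH$ belongs to $\pi(\mathbb C[\Gamma\times\Gamma])$. As $A$ is abelian, we have $\|q_kxq_k^*-x\|\le2\|q_k-x_k\|_2$, and therefore $q_kyq_k^*\to y$.

Let $\eta$ be bounded and supported on a mixing set $E$. The matrix $\langle\pi(\gamma,\delta)\eta,\eta\rangle$ is dominated entrywise by a multiple of $c_E$, so it defines a compact operator on $\ell^2\Gamma$. Since $q_k\to0$ weakly, we get $\langle q_k\eta q_k^*,\eta\rangle\to0$. By approximation the same holds for $y$. Hence $y=0$.

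We finish as in \cite{Oz}. The state $\phi(a\otimes b^{\mathrm{op}})=\lim_\omega\tau(x_\alpha^*ax_\alpha b)$ on $M\odot M^{\mathrm{op}}$ is separately normal. Since $x\in\cH_\temp$, it is continuous for the minimal norm on $C_r^*\Gamma\odot(C_r^*\Gamma)^{\mathrm{op}}$. By exactness $C^*_r\Gamma$ is locally reflexive, and this implies that $\phi$ is continuous for the minimal norm on all of $M\odot M^{\mathrm{op}}$ (see \cite{Oz} or \cite[Lemma~9.2.9]{BO}). For $a,b\in Q$ we have $\phi(a\otimes b^{\mathrm{op}})=\tau(ab)$. So $Q$ is amenable by \cite{Con}.
\end{proof}

\subsection{Two criteria for temperedness}

\begin{lemma}\label{lemma:amenable}
Assume that $\Gamma$ acts topologically amenably on a compact metrizable space $\Delta$. Let $E\subseteq\Omega$ be an invariant set. Assume that there is a measurable map $\beta:E\to\Prob(\Delta)$ with $\beta(\gamma g\delta^{-1})=\gamma\beta(g)$ almost everywhere. Then $E$ is tempered.
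\end{lemma}

\begin{proof}
Integrating the maps that witness amenability on $\Delta$, we see that the action on $\Prob(\Delta)$ is amenable. So the full crossed product $C(\Prob(\Delta))\rtimes\Gamma$ equals the reduced one, and is nuclear. Through $\beta$ and the left action, it acts on $L^2(E)$. This action commutes with the right action of $\Gamma$, which extends to $C^*_r\Gamma$. By nuclearity we obtain a representation of the minimal tensor product, and we restrict it to $C_r^*\Gamma\otimes_{\min}C_r^*\Gamma$.
\end{proof}

Recall that $\Gamma$ has \emph{rapid decay} if $\|f\|_{C^*_r\Gamma}\le P(r)\|f\|_2$ for some polynomial $P$ and all $f$ supported in the ball of radius $r$. This property passes to finite index overgroups and to $\Gamma\times\Gamma$ \cite{Jol}.

\begin{lemma}\label{lemma:positive}
Assume that $\Gamma$ has rapid decay. Let $E\subseteq\Omega$ and $C>0$ be such that $\langle\pi(f)1_E,1_E\rangle\le C\|\lambda(f)\|$ for every nonnegative $f\in\mathbb C[\Gamma\times\Gamma]$. Then $E$ is tempered.
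\end{lemma}

\begin{proof}
Let $\eta$ be supported on $E$, with $|\eta|\le1$. Let $f\in\mathbb C[\Gamma\times\Gamma]$, and put $f_k=(f^**f)^{*k}$. For some polynomial $P$ depending on $f$, we have
\[
\langle\pi(f_k)\eta,\eta\rangle\le\langle\pi(|f_k|)1_E,1_E\rangle\le CP(k)\|f_k\|_2\le CP(k)\|\lambda(f)\|^{2k}.
\]
So the spectral measure of $\pi(f)^*\pi(f)$ at $\eta$ is supported on $[0,\|\lambda(f)\|^2]$. Thus $\eta\in\cH_\temp$.
\end{proof}

\section{Harmonic measures along singular directions}\label{sec:boundary}

From now on $G=\SL_3(\Q_p)$ and $K=\SL_3(\Z_p)$. We fix a lattice $\Gamma$ in $G$ with no subgroup isomorphic to $\Z\times F_2$, and an admissible sequence on $\Gamma$. The goal of this section is Proposition~\ref{prop:rigidity}.

\subsection{Dynamics on the boundary}

The lattice $\Gamma$ is cocompact and virtually torsion-free. It has rapid decay by \cite{RRS}. It acts amenably on the space $\Delta$ of complete flags of $\Q_p^3$, so it is exact \cite[Chapter~5]{BO}. The space $\Delta$ is the set of chambers at infinity of the building of $G$, and the projective plane $\PP=\PP^2(\Q_p)$ is the set of vertices at infinity of one type. We equip $\PP$ with its standard $K$-invariant ultrametric $d$, and with its \emph{harmonic measure} $\nu$, the $K$-invariant probability measure. Balls are closed.

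For each $g\in G$, choose a decomposition $g=k\,\diag(a_1,a_2,a_3)\,k'$ with $k,k'\in K$ and $|a_1|\ge|a_2|\ge|a_3|$. Put
\[
n_1(g)=\log_p|a_1/a_2|,\quad n_2(g)=\log_p|a_2/a_3|,\quad |g|=n_1(g)+n_2(g),\quad \xi(g)=k[e_1].
\]
The length $|\cdot|$ is also defined on $\GL_3(\Q_p)$. On $\Gamma$, it is comparable to a word length. Other choices move $\xi(g)$ by at most $p^{-n_1(g)}$.

\begin{lemma}\label{lemma:contraction}
Let $g,\gamma,\delta\in G$.
\begin{enumerate}
\item We have $|n_i(\gamma g\delta)-n_i(g)|\le|\gamma|+|\delta|$, and $d(\xi(\gamma g\delta),\gamma\xi(g))\le C_{\gamma,\delta}\,p^{-n_1(g)}$.
\item The measure $g\nu$ gives mass at least $1/2$ to $B(\xi(g),p^{-n_1(g)})$.
\item There are sets $T_\gamma,T'_\gamma\subseteq\PP$, each contained in the $p^{-|\gamma|/4}$-neighborhood of a projective line, such that every $\xi\in\PP$ satisfies $\xi\in T_\gamma$ or $\gamma\xi\in T'_\gamma$.
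\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality follows from the usual bounds on the singular values of a product. For the second, note that $g/a_1$ is within $p^{-n_1(g)}$ of a matrix of rank one and norm one with image $\xi(g)$, and multiply this approximation by $\gamma$ and $\delta$.

If $v$ is a unit vector and $v_1$ is the first coordinate of $k'v$, then
\[
d(g[v],\xi(g))\le p^{-n_1(g)}/|v_1| .
\]
This gives (2), because $|v_1|=1$ with probability $p^2/(p^2+p+1)$. It gives (3) when applied to whichever of $\gamma,\gamma^{-1}$ has $n_1\ge|\gamma|/2$.
\end{proof}

The next lemma is the only place where the assumption on $\Gamma$ is used.

\begin{lemma}\label{lemma:stabilizers}
The stabilizer in $\Gamma$ of every point of $\PP$ is amenable.
\end{lemma}

\begin{proof}
After conjugating, the point is $[e_1]$. If its stabilizer is not amenable, then by the Tits alternative it contains a nonabelian free group $\langle s,t\rangle$. Let $a=\diag(p^{-2},p,p)$. The elements $a^{-k}sa^k$ and $a^{-k}ta^k$ stay bounded as $k\to+\infty$. Write $a^k=\gamma_kc_k$, with $\gamma_k\in\Gamma$ and $c_k$ bounded. The pairs $(\gamma_k^{-1}s\gamma_k,\gamma_k^{-1}t\gamma_k)$ take finitely many values. So the centralizer of $\langle s,t\rangle$ in $\Gamma$ is infinite, and contains an element of infinite order. This gives a copy of $\Z\times F_2$.
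\end{proof}

Almost every $g\in\Omega$ has $|g|=\infty$. So $\Omega$ is the disjoint union of a null set and the invariant sets
\[
\Omega_{\mathrm{reg}}=\{n_1=n_2=\infty\},\qquad\Omega_1=\{n_1=\infty,\ n_2<\infty\},\qquad\Omega_2=\{n_1<\infty,\ n_2=\infty\}.
\]
On $\Omega^+=\Omega_{\mathrm{reg}}\cup\Omega_1$, the limit point $\xi(g)\in\PP$ satisfies $\xi(\gamma g\delta^{-1})=\gamma\xi(g)$. On $\Omega_{\mathrm{reg}}$, the same holds for the limit of the planes $k\langle e_1,e_2\rangle$, by duality. We thus get a map to $\Delta$, and Lemma~\ref{lemma:amenable} shows that $\Omega_{\mathrm{reg}}$ is tempered.

\subsection{Construction of the measures}\label{sec:measures}

Choose integers $J_\alpha\to\infty$ along $\omega$, so slowly that $\lim_\omega w_\alpha(\{n_1\ge J_\alpha\})=\ww(\Omega^+)$. Until the end of Section~\ref{sec:boundary}, the letter $m$ denotes one of the two functions $n_1$ and $\min(n_1,J_\alpha)$ on $\Gamma$. For $k\in\Z$, put
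\[
\mu_k=\sum_{g\in\Gamma}w(g)\,2^{-|m(g)-k|}\,g\nu .
\]
These measures have full support, and their total masses satisfy $\sum_k\|\mu_k\|\le3$. For fixed $\gamma\in\Gamma$ and $t\in\Z$, the density of $\gamma\mu_{k+t}$ with respect to $\mu_k$ is bounded above and below, uniformly in $k$ and $\alpha$. By Lemma~\ref{lemma:contraction}(2), every function $\varphi\ge0$ on $\PP$ which is constant on the balls of radius $p^{-k}$ satisfies
\begin{equation}\label{eq:domination}
\sum_{g\,:\,m(g)=k}w(g)\,\varphi(\xi(g))\le2\int\varphi\,d\mu_k .
\end{equation}

Identify each ball of radius $1/p$ in $\PP$ with $p\Z_p^2$, by an isometric affine chart. A lattice $\Lambda$ of $\Q_p^2$ is \emph{$k$-admissible} if $p^k\Z_p^2\subseteq\Lambda\subseteq p\Z_p^2$. The sets $\xi+\Lambda$ then form a partition of $\PP$ into \emph{$\Lambda$-cells}, each of which is a union of balls of radius $p^{-k}$. If $\Lambda$ is $m(g)$-admissible, we put
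\[
u_g(\Lambda)=\log\mu_{m(g)}(\xi(g)+\Lambda).
\]
In the sums below, the index $i$ runs over the integers for which all the lattices involved are $m(g)$-admissible. This is an interval whose ends are at bounded distance from $0$ and from $m(g)$. We write $X\approx Y$ if the limit of $X-Y$ is finite almost everywhere on $\Omega^+$.

\begin{lemma}\label{lemma:martingales}
\begin{enumerate}
\item Let $L'\subseteq L$ be lattices. Then $u_g(p^iL)\approx u_g(p^iL')$ if $i$ or $m(g)-i$ is a constant for which both terms are defined.
\item Let $(\Lambda_i)$ be a decreasing chain of lattices. For each $k$, let $Z_i$ be positive functions on $\PP$, constant on $\Lambda_{i+1}$-cells, and let $\overline Z_i$ be the $\mu_k$-average of $Z_i$ on $\Lambda_i$-cells. Then the maximum over $l$ of $\prod_{i\le l}Z_i/\overline Z_i$, evaluated at $k=m(g)$ and at $\xi(g)$, has an almost everywhere finite limit. The product only involves $k$-admissible lattices.
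\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the ratio $\mu_k(\xi+p^iL)/\mu_k(\xi+p^iL')$ is at least $1$, and its $\mu_k$-average is $[L:L']$. For (2), the products form a positive martingale of mean $1$, so their maximum exceeds $R$ on a set of $\mu_k$-measure at most $\|\mu_k\|/R$. In both cases, apply \eqref{eq:domination} and sum over $k$.
\end{proof}

\subsection{An additive lemma}

Let $V=(\Z/p^2\Z)^2$, with the linear forms $f_1(x,y)=x$, $f_2(x,y)=y$ and $f_3=f_1+f_2$. Any two of them form a coordinate system. Given a probability measure $\theta$ on $V$, let $\theta^{ab}$ be the product of its marginals in the coordinates $(f_a,f_b)$. Put
\[
\rho^{ab}(\theta)=\sum_{v\in V}\sqrt{\theta(v)\theta^{ab}(v)},\qquad\mathcal D(\theta)=\sum_{a<b}\bigl(1-\rho^{ab}(\theta)\bigr).
\]
Let $\bar\theta$ be the image of $\theta$ in $V/pV$. A probability measure on a set of $p^2$ points is \emph{full} if all its atoms lie in $[\frac1{2p^2},\frac3{2p^2}]$, and \emph{trivial} if it has an atom of mass at least $3/4$. These two cases are exclusive.

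\begin{lemma}\label{lemma:additive}
There are $\varepsilon_0,C>0$ with the following properties.
\begin{enumerate}
\item If $\mathcal D(\theta)\le\varepsilon_0$, then $\bar\theta$ is full or trivial. If it is full, then the conditional measures of $\theta$ on all cosets of $pV$ are full.
\item If $\bar\theta$ is full, then $\sum_v(\bar\theta(v)-p^{-2})^2\le C\mathcal D(\theta)$. If $\bar\theta$ is trivial, then $1-\max\bar\theta\le C\mathcal D(\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume first that $\mathcal D(\theta)=0$, so that $x$, $y$ and $x+y$ are pairwise independent. Let $H_x$ and $H_y$ be the subgroups generated by the differences of the possible values of $x$ and of $y$. As $x+y$ is independent of $x$, the law of $y$ is $H_x$-invariant. Symmetrically, the law of $x$ is $H_y$-invariant. So $H_x=H_y$, and $\theta$ is uniform on a coset of $H_x\times H_x$. Every proper subgroup of $\Z/p^2\Z$ is contained in $p\Z/p^2\Z$. Thus either $\theta$ is uniform or $\bar\theta$ is a point mass. Assertion (1) follows by compactness.

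For the same reason, it suffices to prove (2) when $\bar\theta$ is very close to the uniform measure or to a point mass. The quantity $1-\rho^{ab}$ is half a squared Hellinger distance, and such distances do not increase under reduction modulo $p$.

Near the uniform measure, let $\varepsilon\le1/2$ be the largest modulus of a nontrivial Fourier coefficient of $\bar\theta$. Every nontrivial character of $V/pV$ is the product of two nontrivial characters factoring through $f_a$ and $f_b$, for some $a\ne b$. Hence $\varepsilon\le\varepsilon^2+O(\sqrt{\mathcal D(\theta)})$, and $\varepsilon^2=O(\mathcal D(\theta))$.

Near a point mass, say at $0$, let $\eta=1-\bar\theta(0)\le1/(4p^2)$. Some $v\ne0$ has $\bar\theta(v)\ge\eta/p^2$. Two of the forms do not vanish at $v$, and the corresponding product measure gives $v$ mass at most $\eta^2$. So $\mathcal D(\theta)\ge\frac12(\sqrt\eta/p-\eta)^2\ge\eta/(8p^2)$.
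\end{proof}

\subsection{Rigidity}

Write $m=m(g)$ and $b_j=\mu_m(B(\xi(g),p^{-j}))$.

\begin{prop}\label{prop:rigidity}
Outside a tempered set, almost every $g\in\Omega^+$ has both of the following properties.
\begin{enumerate}
\item Either $\sup_jp^{2j}b_j/b_1<\infty$, or $\sup_jb_1/b_j<\infty$.
\item Either $\sup_jp^{2j}b_m/b_{m-j}<\infty$, or $\sup_jb_{m-j}/b_m<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal T$ be the tree of homothety classes of lattices in $\Q_p^2$. The charts identify $\Q_p^2$ with the tangent plane at any $\xi\in\PP$, and hence $\partial\mathcal T$ with the set of flags whose point is $\xi$. For $\gamma\in\Gamma$, the derivative $D\gamma(\xi)\in\GL_2(\Q_p)$ acts on $\mathcal T$, compatibly with the action of $\gamma$ on flags.

\medskip\noindent\textbf{Step 1: Slopes.}
Let $e$ be an oriented edge of $\mathcal T$. Represent its origin and terminus by lattices $L$ and $L'$ with $L\supset L'\supset pL$, and put
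\[
s_g(e)=\sum_i\bigl(u_g(p^iL)-2u_g(p^iL')+u_g(p^{i+1}L)\bigr).
\]
By Lemma~\ref{lemma:martingales}(1), adding or removing boundedly many terms at the ends of such a sum changes it by a quantity $\approx0$. The reversed edge $\bar e$ is represented by $L'\supset pL$. The sum $s_g(e)+s_g(\bar e)$ telescopes, so
\begin{equation}\label{eq:antisymmetry}
s_g(e)+s_g(\bar e)\approx0 .
\end{equation}

Let $e'\ne e$ be an edge with the same origin, represented by $L\supset L''$. Then $s_g(e)+s_g(e')=-2\sum_i\log Z_i+O$, where $O\approx0$ and
\[
Z_i=\frac{\mu_m(\xi+p^iL')\,\mu_m(\xi+p^iL'')}{\mu_m(\xi+p^iL)\,\mu_m(\xi+p^{i+1}L)},\qquad\xi=\xi(g).
\]
Since $L/pL\simeq L/L'\times L/L''$, the average of $Z_i$ on every $p^iL$-cell is $1$. Lemma~\ref{lemma:martingales}(2) gives
\begin{equation}\label{eq:convexity}
\lim_\omega\bigl(s_g(e)+s_g(e')\bigr)>-\infty\quad\text{almost everywhere.}
\end{equation}

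\medskip\noindent\textbf{Step 2: Equivariance.}
Fix $\gamma,\delta\in\Gamma$, and write $g'=\gamma g\delta^{-1}$ and $A=D\gamma(\xi(g))$. We claim that $s_{g'}(Ae)\approx s_g(e)$.

The map $\gamma$ is analytic, with invertible derivative. So $\xi\mapsto D\gamma(\xi)L$ is locally constant, and $\gamma(\xi+p^iL)=\gamma\xi+p^iD\gamma(\xi)L$ for all large $i$, uniformly in $\xi$. By Lemma~\ref{lemma:contraction}(1), it follows that $\gamma(\xi(g)+p^iL)=\xi(g')+p^iAL$, except for boundedly many $i$ at each end of the range. The same holds for $L'$.

The difference $t=m(g')-m(g)$ takes finitely many values, so we may fix it. Let $(\Lambda_l)$ be the chain $\dots\supset p^iL\supset p^iL'\supset p^{i+1}L\supset\cdots$. Let $\psi_l$ be the $\mu_k$-average, on $\Lambda_l$-cells, of the density of $\gamma^{-1}\mu_{k+t}$ with respect to $\mu_k$. Then, for $k=m(g)$,
\[
s_{g'}(Ae)-s_g(e)\approx\sum_l\pm\log(\psi_{l+1}/\psi_l)(\xi(g)),
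\]
with alternating signs. The sequence $(\psi_l)$ is a martingale with values in a fixed compact subset of $(0,\infty)$. Hence
\[
\log(\psi_{l+1}/\psi_l)=(\psi_{l+1}-\psi_l)/\psi_l+O\bigl((\psi_{l+1}-\psi_l)^2\bigr),\qquad\sum_l\int(\psi_{l+1}-\psi_l)^2\,d\mu_k=O(\|\mu_k\|).
\]
The terms $(\psi_{l+1}-\psi_l)/\psi_l$ are pairwise orthogonal. So the alternating sum has norm $O(\|\mu_k\|)$ in $L^1(\mu_k)$. The claim follows from \eqref{eq:domination}.

\medskip\noindent\textbf{Step 3: The tempered set.}
Say that $e$ is \emph{descending} if $\lim_\omega s_g(e)=-\infty$, and \emph{level} if this limit is finite. For almost every $g$, relations \eqref{eq:antisymmetry} and \eqref{eq:convexity} hold for all edges. So every edge is level, or descending for exactly one orientation. Moreover, if a descending edge leaves a vertex, then all the other edges at this vertex descend towards it.

If a descending edge leaves every vertex, then these edges all point to one end of $\mathcal T$. Otherwise, the vertices that no descending edge leaves span a subtree $\mathcal S(g)$, all of whose edges are level.

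Let $F$ be the set of $g\in\Omega^+$ for which $\mathcal S(g)$ exists and has at least three ends. For $g\notin F$, we have a canonical set of one or two ends, or else $\mathcal S(g)$ is bounded. Take the uniform measure on these ends in the first case, and the visual measure from the center of $\mathcal S(g)$ in the second. This gives a probability measure on the flags at $\xi(g)$. By Step~2, the set $F$ is invariant and Lemma~\ref{lemma:amenable} applies. So $\Omega^+\setminus F$ is tempered.

\medskip\noindent\textbf{Step 4: Summability of the defects.}
For $g\in F$, the tree $\mathcal S(g)$ contains a tripod with legs of length $2$. There are countably many tripods in $\mathcal T$, so we may fix one, and consider the $g$ for which its six edges are level. Represent its legs by lattices $L\supset L_a'\supset L_a$, for $a=1,2,3$, where each inclusion has index $p$. Denote the edges of the $a$-th leg by $e_a$ and $e'_a$. We identify $L/p^2L$ with $V$ in such a way that $L_a/p^2L=\ker f_a$.

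Expanding the definitions, we see that $u_g(p^iL)-2u_g(p^iL_a)+u_g(p^{i+2}L)$ is the sum of three quantities: the $i$-th term of $s_g(e_a')$, the mean of the $i$-th and $(i+1)$-th terms of $s_g(e_a)$, and
\[
\tfrac12\bigl(u_g(p^iL)-2u_g(p^{i+1}L)+u_g(p^{i+2}L)\bigr).
\]
The last quantity telescopes when summed over $i$. As the edges are level, it follows that for $a\ne b$, the sum $\sum_iD_i^{ab}$ has a finite limit, where
\[
D_i^{ab}=u_g(p^iL)+u_g(p^{i+2}L)-u_g(p^iL_a)-u_g(p^iL_b).
\]

Let $\theta_i$ be the probability measure induced by $\mu_m$ on the set of $p^{i+2}L$-cells inside $\xi(g)+p^iL$. We view it as a measure on $V$, defined up to translation. Then $e^{-D_i^{ab}}$ is the value of $\theta_i^{ab}/\theta_i$ at the cell of $\xi(g)$. So the average of $e^{-D_i^{ab}/2}$ on the $p^iL$-cell is $\rho^{ab}(\theta_i)$. Apply Lemma~\ref{lemma:martingales}(2) separately to the even and to the odd indices. We find that
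\[
\sum_i-\log\rho^{ab}(\theta_i)-\frac12\sum_iD_i^{ab}
\]
does not tend to $+\infty$. Since $1-\rho\le-\log\rho$, we conclude that
\begin{equation}\label{eq:summable}
\lim_\omega\sum_i\mathcal D(\theta_i)<\infty
\end{equation}
for almost every $g$ under consideration.

\medskip\noindent\textbf{Step 5: Conclusion.}
Call an index $i$ full or trivial according to the type of $\bar\theta_i$. By \eqref{eq:summable}, the number of indices with $\mathcal D(\theta_i)>\varepsilon_0$ has a finite limit. By Lemma~\ref{lemma:additive}(1), every other index is full or trivial, and if it is full then so is its successor. So the number of changes of type has a finite limit. In particular, the type of the index $j$ is the same for all large fixed $j$, and is full or trivial. The same holds for the index $m-j$.

Put $t_i=\mu_m(\xi(g)+p^{i+1}L)/\mu_m(\xi(g)+p^iL)$. We use Lemma~\ref{lemma:martingales}(2) three more times. First take $Z_i=(p^2t_i)^{\pm1}$ if $i$ is full, and $Z_i=1$ otherwise. For both signs, $\overline Z_i=1+O(\mathcal D(\theta_i))$ by Lemma~\ref{lemma:additive}(2). By \eqref{eq:summable}, the partial products of $p^2t_i$ over the full indices are therefore bounded above and below. So $\prod_{i\in I}p^2t_i$ is bounded, uniformly over all intervals $I$ of full indices.

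Next take $Z_i=2$ if $i$ is trivial and $\xi(g)$ is not in the subcell of mass at least $3/4$, and $Z_i=1$ otherwise. Again $\overline Z_i=1+O(\mathcal D(\theta_i))$. So the number of indices with $Z_i=2$ has a finite limit. For the other trivial indices, we have $t_i\ge3/4$ and $1-t_i\le C\mathcal D(\theta_i)$, so the product of these $t_i$ is bounded below. Finally, each $t_i$ with $i$ or $m-i$ fixed has a positive limit, by Lemma~\ref{lemma:martingales}(1).

We have obtained the alternatives (1) and (2) for the $p^iL$-cells in place of the balls. At each end of the range, the first alternative holds if the eventual type is full, and the second if it is trivial. The $p^iL$-cell of $\xi(g)$ lies between the balls of radii $p^{-i\pm i_0}$, for some $i_0$ depending only on $L$. So monotonicity and Lemma~\ref{lemma:martingales}(1) give the statement for balls.
\end{proof}

\section{Solidity among lattices in $\SL_3(\Q_p)$}\label{sec:lattices}

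In this section we go through the alternatives of Proposition~\ref{prop:rigidity}, and prove Theorem~\ref{theo:main}.

\subsection{Reduction to two cases}

Let $\mu_\infty$ be the weak-$*$ limit along $\omega$ of the measures $\mu_{J_\alpha}$ built with $m=\min(n_1,J_\alpha)$. This is a finite quasi-invariant measure on $\PP$. By \eqref{eq:domination}, the image of $\ww|_{\Omega^+}$ under $\xi$ is at most $2\mu_\infty$. From now on, $\mu_k$ denotes the measure built with $m=n_1$, and we put
\[
M_j(g)=\mu_{n_1(g)}\bigl(B(\xi(g),p^{j-n_1(g)})\bigr).
\]
We consider the following conditions on $g\in\Omega_1$.
\begin{itemize}
\item[(A)] $\sup_jp^{2j}\mu_\infty(B(\xi(g),p^{-j}))<\infty$.
\item[(B)] $\sup_jp^{2j}w(g)/M_j(g)<\infty$.
\item[(C)] $\sup_jM_j(g)/w(g)<\infty$.
\end{itemize}

\begin{lemma}\label{lemma:cases}
Outside a tempered set, almost every $g\in\Omega_1$ satisfies \textup{(A)}, and also satisfies \textup{(B)} or \textup{(C)}.
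\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:rigidity}(1) with $m=\min(n_1,J_\alpha)$. Outside a tempered set, either (A) holds or $\xi(g)$ is an atom of $\mu_\infty$. The atoms form a countable $\Gamma$-invariant set. Their stabilizers are amenable by Lemma~\ref{lemma:stabilizers}, so there is an equivariant map from this set to $\Prob(\Delta)$. By Lemma~\ref{lemma:amenable}, the set of $g$ such that $\xi(g)$ is an atom is tempered.

The second assertion follows from Proposition~\ref{prop:rigidity}(2) with $m=n_1$, once we know that $w(g)$ and $M_0(g)$ are comparable almost everywhere on $\Omega_1$. We have $w(g)\le2M_0(g)$ by \eqref{eq:domination}. Conversely, fix $R$. Suppose that $g,g'\in\Gamma$ have $n_2\le R$ and the same value $k$ of $n_1$, and that $d(\xi(g),\xi(g'))\le p^{-k}$. Then $|g^{-1}g'|$ is bounded in terms of $R$. As $\Gamma$ is discrete, we get
\[
\sum_{g\,:\,n_2(g)\le R}M_0(g)\le C_R\sum_k\|\mu_k\|\le3C_R .
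\]
So $M_0/w$ is finite almost everywhere on $\{n_2\le R\}$.
\end{proof}

\subsection{The uniform case}

Normalize the Haar measure of $G$ so that $\Gamma$ has covolume $1$. Let $K(N)$ be the principal congruence subgroup of level $p^N$ in $K$. It is normalized by $\GL_3(\Z_p)$.

\begin{lemma}\label{lemma:counting}
For every $N$ there is $R$ with the following property. If $h\in\GL_3(\Q_p)$ and $g\in G$ satisfy $|h^{-1}g|\ge R$, then the set $S=hK(N)h^{-1}gK(N)$ contains at most $2\,\vol(S)$ elements of $\Gamma$.
\end{lemma}

\begin{proof}
The group $\Q_p^*G$ has finite index in $\GL_3(\Q_p)$. So $S=h_0K_1cK_2$, where $h_0\in G$, $K_2=K(N)$, the group $K_1$ belongs to a finite list of compact open subgroups, and $|c|$ differs from $|h^{-1}g|$ by a bounded amount. Let $\varphi_1$ and $\varphi_2$ be the functions on $\Gamma\backslash G$ obtained by summing the $\Gamma$-translates of $1_{h_0K_1}$ and $1_{K_2}$. Unfolding gives
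\[
\frac{\#(\Gamma\cap S)}{\vol(S)}=\frac1{\vol(K_1)\vol(K_2)}\int_{\Gamma\backslash G}\varphi_1(x)\varphi_2(xc)\,dx .
\]
By the Howe--Moore theorem \cite{HM}, this tends to $1$ as $c\to\infty$. The convergence is uniform, since $\Gamma\backslash G/K_1$ is finite and so there are only finitely many possible functions $\varphi_1$.
\end{proof}

\begin{prop}\label{prop:uniform}
The set of $g\in\Omega_1$ that satisfy \textup{(B)} is tempered.
\end{prop}

\begin{proof}
Fix $R$, and let $E$ be the set of $g\in\Omega_1$ for which both $n_2(g)$ and the supremum in (B) are at most $R$. It suffices to show that $E$ is tempered. For $j\in\N$, define a function $Y$ on $G$, depending on $j$ and $\alpha$, by
\[
Y(g)=\bigl(p^{-2j}M_j(g)\bigr)^{1/2}\quad\text{if }n_1(g)>j\text{ and }n_2(g)\le R,
\]
and $Y(g)=0$ otherwise. The set $\{n_1=k,\ n_2\le R\}$ has volume $O(p^{2k})$. The group $K$ permutes transitively the balls of radius $p^{j-k}$, and there are at least $p^{2(k-j)}$ of them. Hence $\|Y\|_{L^2(G)}^2\le C\sum_k\|\mu_k\|\le3C$, where $C$ does not depend on $j$ or $\alpha$.

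Fix $\gamma,\delta\in\Gamma$, and put $Z(g)=Y(g)Y(\gamma g\delta^{-1})$. We claim that if $j$ is large enough in terms of $\gamma$ and $\delta$, then for all $\alpha$,
\begin{equation}\label{eq:sum-integral}
\sum_{g\in\Gamma}Z(g)\le2\int_GZ(g)\,dg .
\end{equation}
Choose $N$ large in terms of $\gamma$ and $\delta$, and then $j\ge N$ large. Let $g=kak'$ be a point where $Z\ne0$, with $a=\diag(a_1,a_2,a_3)$. Put
\[
t=n_1(g)-j,\qquad a_0=\diag(p^{-t},1,1),\qquad h=ka_0,\qquad S(g)=hK(N)h^{-1}gK(N).
\]
The group $hK(N)h^{-1}$ only depends on the lattice $h\Z_p^3$. So it only depends on $t$ and on the ball of radius $p^{-t}$ around $\xi(g)$.

Write an element of $K(N)$ as $v_-v_0v_+$. Here the three factors lie in $K(N)$, and are lower unipotent, diagonal and upper unipotent with respect to blocks of sizes $1$ and $2$. Then
\[
hv_-v_0v_+h^{-1}g=k\,(a_0v_-a_0^{-1})\,v_0\;a\;(a^{-1}a_0v_+a_0^{-1}a)\,k' .
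\]
The first bracket belongs to $K(N+t)$, and the second to $K(N)$. So every $\tilde g\in S(g)$ lies in $K(N)gK(N)$, and satisfies $d(\xi(\tilde g),\xi(g))\le p^{-N-t}$. In particular $S(\tilde g)=S(g)$ and $Y(\tilde g)=Y(g)$.

Since $N$ is large, $\gamma\tilde g\delta^{-1}$ lies in $K\gamma g\delta^{-1}K$. By Lemma~\ref{lemma:contraction}(1), the points $\xi(\gamma\tilde g\delta^{-1})$ and $\xi(\gamma g\delta^{-1})$ are at distance $O(p^{-N-t})$, which is at most $p^{j-n_1(\gamma g\delta^{-1})}$. Thus $Z(\tilde g)=Z(g)$. So the sets $S(g)$ partition the set where $Z\neq0$, and $Z$ is constant on each of them. As $|h^{-1}g|\ge j$, inequality \eqref{eq:sum-integral} follows from Lemma~\ref{lemma:counting}.

Let $\sigma$ be the left-right representation of $G\times G$ on $L^2(G)$. The group $G$ is of type I \cite{Ber}, so $C_r^*G$ is nuclear, and $\sigma$ is weakly contained in the regular representation of $G\times G$. Its restriction to $\Gamma\times\Gamma$ is therefore tempered.

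Now let $f\in\mathbb C[\Gamma\times\Gamma]$ be nonnegative. Choose $j$ such that \eqref{eq:sum-integral} holds on the support of $f$. On $E$ we have $w\le2RY^2$ for $\omega$-almost every $\alpha$. Therefore
\[
\langle\pi(f)1_E,1_E\rangle\le2R\lim_\omega\sum_{\gamma,\delta}f(\gamma,\delta)\sum_{g\in\Gamma}Y(g)Y(\gamma g\delta^{-1})\le4R\lim_\omega\langle\sigma(f)Y,Y\rangle\le12RC\|\lambda(f)\| .
\]
We conclude with Lemma~\ref{lemma:positive}.
\end{proof}

\subsection{The isolated case}

\begin{prop}\label{prop:isolated}
Let $E\subseteq\Omega_1$ be a measurable set on which the suprema in \textup{(A)} and \textup{(C)} are at most $R$. There is $C>0$ such that for all $\gamma\in\Gamma$ and $s\in\N$,
\[
\sum_{|\delta|=s}c_E(\gamma,\delta)\le C(1+s)\,p^{-|\gamma|/8}.
\]
\end{prop}

\begin{proof}
We first show that for every $h\in\Omega$,
\begin{equation}\label{eq:thin}
\#\{\delta\in\Gamma: |\delta|=s,\ h\delta\in E\}\le4R(2s+1).
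\end{equation}
The difference $n_1(h\delta)-n_1(h)$ takes at most $2s+1$ values. Consider those $\delta$ for which it takes a given value, so that the elements $h\delta$ have the same $n_1=k$. By Lemma~\ref{lemma:contraction}(1), the points $\xi(h\delta)$ lie in one ball $B$ of radius $p^{j-k}$, where $j$ only depends on $s$. By \eqref{eq:domination}, the weights $w(h\delta)$ add up to at most $2\mu_k(B)$. By (C), each of them is at least $\mu_k(B)/2R$, for $\omega$-almost every $\alpha$. This proves \eqref{eq:thin}.

By (A), the set of $g\in E$ with $\xi(g)$ in a given ball of radius $p^{-j}$ has measure at most $2Rp^{-2j}$. The $p^{-j}$-neighborhood of a line is covered by $O(p^j)$ such balls. So, with the notation of Lemma~\ref{lemma:contraction}(3),
\begin{equation}\label{eq:tube}
\ww\bigl(\{g\in E:\xi(g)\in T_\gamma\cup T'_\gamma\}\bigr)=O(p^{-|\gamma|/4}).
\end{equation}

Fix $\gamma$. Split the set $\{g\in E:\gamma g\delta^{-1}\in E\}$ into two parts: the part $U_\delta$ where $\xi(g)\in T_\gamma$, and the rest $W_\delta$. Let $U_\delta'$ and $W_\delta'$ be their images under $(\gamma,\delta)$. By Lemma~\ref{lemma:contraction}(3), the map $\xi$ sends $W_\delta'$ into $T'_\gamma$. The Cauchy--Schwarz inequality gives
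\[
c_E(\gamma,\delta)\le\sqrt{\ww(U_\delta)\ww(U_\delta')}+\sqrt{\ww(W_\delta)\ww(W'_\delta)} .
\]
As $\delta$ ranges over the elements of length $s$, each of these four families of subsets of $E$ has multiplicity $O(1+s)$. This is \eqref{eq:thin}, applied to $h=\gamma g$ or $h=\gamma^{-1}g$. So $\sum_\delta\ww(U'_\delta)$ and $\sum_\delta\ww(W_\delta)$ are $O(1+s)$. By \eqref{eq:tube}, the sums $\sum_\delta\ww(U_\delta)$ and $\sum_\delta\ww(W'_\delta)$ are $O((1+s)p^{-|\gamma|/4})$. A second application of Cauchy--Schwarz ends the proof.
\end{proof}

\subsection{Solidity}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
If $\Gamma$ contains $\Z\times F_2$, then the relative commutant of $L\Z$ contains $LF_2$, and $L\Gamma$ is not solid. Assume now that $\Gamma$ does not contain $\Z\times F_2$. We fix an admissible sequence and check the hypothesis of Lemma~\ref{lemma:criterion}.

The transposed group $\Gamma^{\mathsf T}$ is a lattice isomorphic to $\Gamma$, so all of the above applies to it. The maps $g\mapsto g^{\mathsf T}$ and $g\mapsto(g^{\mathsf T})^{-1}$ preserve lengths, and carry admissible sequences, tempered sets and mixing sets for $\Gamma$ to the same objects for $\Gamma^{\mathsf T}$. The first map preserves $n_1$ and $n_2$, and exchanges the left and right actions. The second exchanges $n_1$ and $n_2$.

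For $R\in\N$, let $E_R$ be the set of $g\in\Omega_1$ such that the suprema in (A) and (C) are at most $R$, both for $g$ and for $g^{\mathsf T}$. By Lemma~\ref{lemma:cases} and Proposition~\ref{prop:uniform}, applied to $\Gamma$ and to $\Gamma^{\mathsf T}$, the set $\Omega_1\setminus\bigcup_RE_R$ is tempered.

Proposition~\ref{prop:isolated}, applied to $\Gamma$, bounds the row sums of $c_{E_R}^{r,s}$ by $C(1+s)p^{-r/8}$. Applied to $\Gamma^{\mathsf T}$, it bounds the column sums by $C(1+r)p^{-s/8}$. The Schur test gives
\[
\|c_{E_R}^{r,s}\|\le C\sqrt{(1+r)(1+s)}\;p^{-(r+s)/16}.
\]
So $E_R$ is mixing.

The second symmetry provides an increasing sequence of mixing sets $E'_R\subseteq\Omega_2$ whose union has a tempered complement in $\Omega_2$. Since $\Omega_1$ and $\Omega_2$ are disjoint and invariant, the sets $E_R\cup E_R'$ are mixing. Finally, $\Omega_{\mathrm{reg}}$ is tempered. Lemma~\ref{lemma:criterion} shows that $L\Gamma$ is solid.
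\end{proof}

\section{Applications to bi-exactness and measure equivalence}\label{sec:applications}

We recall a classical construction of lattices. Let $F$ be an imaginary quadratic field in which $p$ splits. Let $\mathcal A$ be a central simple $F$-algebra of degree $3$ which is split at the places above $p$. Assume that $\mathcal A$ carries an involution of the second kind which is positive definite at infinity. Its special unitary group $\mathbf G$ is defined over $\Q$. The group $\mathbf G(\mathbb R)$ is compact, and $\mathbf G(\Q_p)\simeq\SL_3(\Q_p)$. So the $p$-arithmetic subgroups of $\mathbf G(\Q)$ are lattices in $\SL_3(\Q_p)$ \cite{Bor}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Choose a second prime $\ell$ which splits in $F$. Let $\mathcal A$ be the division algebra with invariants $1/3$ and $-1/3$ at the two places above $\ell$, and split elsewhere. Its corestriction to $\Q$ is trivial, so it has an involution of the second kind, which can be chosen positive definite at infinity. Let $\Gamma$ be a torsion-free $p$-arithmetic subgroup of the corresponding group $\mathbf G(\Q)$.

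The scalars in $\mathbf G(\Q)$ have finite order. So every nontrivial element of $\Gamma$ generates a maximal subfield of $\mathcal A$, and its centralizer is abelian. Hence $\Gamma$ does not contain $\Z\times F_2$, and $L\Gamma$ is solid by Theorem~\ref{theo:main}. By the Borel density theorem, the nontrivial conjugacy classes of a torsion-free lattice in $\SL_3(\Q_p)$ are infinite. So $L\Gamma$ is a $\mathrm{II}_1$ factor.

Now take $\mathcal A=\mathrm{Mat}_3(F)$ with the standard involution, and let $\Gamma'$ be a torsion-free $p$-arithmetic subgroup. Its intersection with the upper left block $\mathrm{SU}_2$ is a lattice in $\SL_2(\Q_p)$, so it contains $F_2$. As $p$ splits in $F$, the group $\Gamma'$ also contains an element $\diag(z,z,z^{-2})$ of infinite order, which commutes with this block. Thus $\Gamma'$ contains $\Z\times F_2$. The factor $L\Gamma'$ is not solid, and so $\Gamma'$ is not bi-exact.

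Being lattices in the same group, $\Gamma$ and $\Gamma'$ are measure equivalent. By Sako's theorem \cite{Sak}, the group $\Gamma$ is not bi-exact either.
\end{proof}

\end{document}
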